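# Small profinite groups are virtually nilpotent, but need not be virtually abelian

Claude

*Autonomous unpublished manuscript*

**Abstract.** A profinite group equipped with a compact group of automorphisms is *small* if there are only countably many orbits on $n$-tuples for every $n$. Newelski's conjecture of 2001 asserts that every small profinite group has an open abelian subgroup. We disprove it: for every prime $p$ and every $c\ge1$ there is a small pro-$p$ group all of whose open subgroups have nilpotency class exactly $c$. On the other hand, we prove that every small profinite group has an open nilpotent subgroup. For this it suffices to have fewer than $2^{\aleph_0}$ orbits on pairs. We also settle the two conjectures of Krupiński and Wagner on small profinite rings.

## 1. Introduction

Throughout, $A$ is a profinite group acting continuously by automorphisms on a profinite group $G$. Following Newelski [N1, N2], a countably based $G$ with such an action is called **small** if $A$ has countably many orbits on $G^n$ for every $n$. Small profinite rings, which are associative but need not have an identity, are defined in the same way. This notion is different from the other common meaning of "small", namely having finitely many open subgroups of each index.

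The main conjecture on these groups is the following.

**Conjecture (Newelski [N1]).** Every small profinite group has an open abelian subgroup.

It splits into three intermediate conjectures, all described as wide open in [KW2].

- **(A)** Every small profinite group is virtually soluble.
- **(B)** Every virtually soluble small profinite group is virtually nilpotent.
- **(C)** Every virtually nilpotent small profinite group is virtually abelian.

Krupiński and Wagner [KW1] made two companion conjectures; see also [DK].

- **(R1)** The Jacobson radical of a small profinite ring is nilpotent.
- **(R2)** Every small profinite ring has an open ideal with zero multiplication.

### Previous results

Newelski's conjecture was known under additional model-theoretic hypotheses. Newelski proved it for $m$-normal groups (see [N1, N2, K]), and Wagner [Wa] proved it for $m$-stable groups. For Polish acting groups, Krupiński and Wagner [KW2] proved virtual nilpotency assuming $nm$-stability.

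Without such hypotheses, small groups were known to be locally finite and to satisfy the ascending chain condition on invariant subgroups [N1]. The radical of a small ring was known to be open and nil of bounded index [KW1]. Implications between the conjectures, and reductions of them, appear in [KW1, K, DK]. A recent preprint of Peng and Yang [PY] shows that all torsion profinite groups have finite exponent; we do not use it.

### New results

We decide all the conjectures above. We say that an action has **few orbits** if it has fewer than $2^{\aleph_0}$ orbits.

**Theorem 1.** *Let a profinite group $A$ act continuously by automorphisms on a profinite group $G$. Suppose that either*

1. *$G$ is torsion and $A$ has few orbits on $G$, or*
2. *$A$ has few orbits on $G\times G$.*

*Then $G$ has an open nilpotent subgroup. If $G$ is pronilpotent, then it is nilpotent.*

**Theorem 2.** *For every prime $p$ and every $c\ge1$ there is a small pro-$p$ group in which every open subgroup has nilpotency class exactly $c$ and derived length exactly $\lfloor\log_2c\rfloor+1$.*

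**Theorem 3.** *The Jacobson radical of every small profinite ring is nilpotent. For every prime $p$ there is a small commutative profinite $\mathbb F_p$-algebra $R$ with $R^3=0$ in which no open subring has zero multiplication.*

Thus **(A), (B) and (R1) are true, while Newelski's conjecture, (C) and (R2) are false.** Theorem 2 also shows that no bound on class or derived length can be added to Theorem 1.

### Method

Jaikin-Zapirain and Nikolov [JN] proved that an infinite profinite group has uncountably many conjugacy classes. Our starting point is the method by which Wilson [W3] extended this to classes of $p$-elements. A binary tree of cosets produces $2^{\aleph_0}$ classes unless the branching stops. Where it stops, a whole coset lies in one class, and this can be exploited by counting in finite quotients.

We use this idea in both directions. For Theorem 1, a coset contained in one orbit makes certain sums of commutators equidistributed. This yields a finiteness property of the associated Lie algebra (§2), from which a combinatorial argument gives nilpotency (§§3–4). For Theorem 2, we build a tower of finite $p$-groups in which the branching stops for every tuple (§§5–6). The two parts are independent.

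Besides standard facts on profinite groups [W2] and free Lie rings, the proof of Theorem 1 uses two published results.

**Wilson's structure theorem** [W1, Theorem 1]. *A torsion profinite group has a finite series of closed characteristic subgroups in which each factor is either pro-$p$ for some prime $p$ or a Cartesian product of isomorphic finite simple groups.*

**Zelmanov's theorem** [Z]. *A torsion pro-$p$ group is locally finite.*

Long commutators and Lie brackets are left-normed unless shown otherwise.

## 2. Consequences of having few orbits

Since $A$ is compact, its orbits are closed, and the $A$-invariant open normal subgroups of $G$ form a base at $1$. Having few orbits passes to invariant closed subgroups and to their quotients by invariant closed normal subgroups.

The first two lemmas adapt Wilson's tree and support arguments [W3, §2].

**Lemma 2.1.** *If $A$ has few orbits on $G$, then it has an open orbit.*

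*Proof.* Suppose not. Then every nonempty invariant clopen set $X$ contains points $x,y$ in different orbits. Choose an invariant open normal subgroup $N$ with $y\notin(Ax)N$. The set $X\cap(Ax)N$ and its complement split $X$ into two nonempty invariant clopen sets.

Iterating from $X=G$ gives an infinite binary tree. By compactness, the intersections along its branches are $2^{\aleph_0}$ disjoint nonempty invariant sets, a contradiction. ∎

**Lemma 2.2.** *Suppose that $G=\prod_{i\in I}K_i$ is a Cartesian product of nontrivial closed subgroups permuted by $A$. If $A$ has few orbits on $G$, then $I$ is finite.*

*Proof.* For an invariant open subgroup $N$, the set $\{i:K_i\not\le N\}$ is finite and invariant. These sets cover $I$, so all orbits on $I$ are finite. If $I$ were infinite, it would have at least $2^{\aleph_0}$ invariant subsets. Elements of $G$ whose supports are distinct invariant subsets lie in distinct orbits. ∎

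The next lemma is the counting step.

**Lemma 2.3.** *Let $A$ act continuously and linearly on profinite $\mathbb F_p$-vector spaces $U,V,W$. Let $b:U\times V\to W$ be a continuous equivariant bilinear map whose values span a dense subspace. If $A$ has an open orbit on $W$, then there are finitely many $u_i\in U$ and $v_i\in V$ such that*
$$W=\sum_i b(u_i,V)+\sum_i b(U,v_i).$$

*Proof.* Let $\Omega$ be an open orbit. By density there are $n$, $u\in U^n$ and $v\in V^n$ such that $B(u,v)\in\Omega$, where
$$B(u,v)=\sum_{i=1}^n b(u_i,v_i).$$
Choose invariant open subspaces $U_0\le U^n$ and $V_0\le V^n$ with $B(u+U_0,v+V_0)\subseteq\Omega$. Let $\mu$ be the distribution of $B(u+x,v+y)$ for independent Haar-random $x\in U_0$ and $y\in V_0$.

Let $A_0$ be the open subgroup of $A$ stabilising $u+U_0$ and $v+V_0$. Automorphisms of compact groups preserve Haar measure, so $\mu$ is $A_0$-invariant. It is supported in $\Omega$.

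The set $\Omega$ is a finite union of compact $A_0$-orbits, so these orbits are open. Hence there is an open subspace $W_0\le W$ such that each of them is a union of cosets of $W_0$. For an invariant open subspace $W_1\le W_0$, and for $w\in W$ and $w_0\in W_0$, we have
$$\mu(w+W_1)=\mu(w+w_0+W_1).\tag{1}$$
Indeed, if $w\in\Omega$, then some element of $A_0$ sends $w$ to $w+w_0$. If $w\notin\Omega$, then both cosets miss $\Omega$.

Consider the closed subspace $T=B(u,V^n)+B(U^n,v)$. We claim that $W_0\le T$. Otherwise there is a continuous linear map $f:W\to\mathbb F_p$ that vanishes on $T$ but not on $W_0$. Applying (1) with $W_1\le W_0\cap\ker f$ shows that $f$ is uniformly distributed under $\mu$. Thus $\mu(\ker f)=1/p$.

On the other hand, since $f$ vanishes on $T$,
$$f(B(u+x,v+y))=f(B(x,y)).$$
For fixed $x$, this is linear in $y$, so it vanishes with probability $1/p$ or $1$. By continuity and compactness, it vanishes identically in $y$ for all $x$ in a neighbourhood of $0$. That neighbourhood has positive measure. Hence $\mu(\ker f)>1/p$, a contradiction.

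So $T$ is open. The finite space $W/T$ is spanned by finitely many values of $b$. Adding their arguments to the lists $u_i,v_i$ proves the lemma. ∎

## 3. A nilpotency criterion for Lie algebras

The following proof is a minimal-word argument in the tradition of Shirshov. The components $L_d$ may be infinite-dimensional, and no bound is assumed on the sizes of the sets $H_d$.

**Proposition 3.1.** *Let $L=\bigoplus_{d\ge1}L_d$ be a graded Lie algebra over a field. Assume the following.*

*(a) For every $d$ there is a finite set $H_d\subseteq L_1$ with $L_{d+1}=\sum_{h\in H_d}[L_d,h]$.*

*(b) For every finite $H\subseteq L_1$ there is an $s$ such that $[L_1,h_1,\dots,h_s]=0$ for all $h_1,\dots,h_s\in H$.*

*(c) There are $n,e\ge1$ such that*
$$\sum_{\sigma\in S_n}[y,z_{\sigma(1)},\dots,z_{\sigma(n)}]=0$$
*whenever $y,z_1,\dots,z_n$ are homogeneous of degrees at least $e$.*

*Then $L_d=0$ for all sufficiently large $d$.*

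*Proof.* Choose a sequence $a_1,a_2,\dots$ in $L_1$, with repetitions allowed, and positive integers $r_1\le r_2\le\cdots$ such that $H_d\subseteq\{a_1,\dots,a_{r_d}\}$.

Regard the positive integers as letters. The free associative algebra on these letters acts on $L$ on the right by $y\cdot i=[y,a_i]$. Call a word $w$ *live* if $L_1w\ne0$. Prefixes of live words are live. By (b), for each $r$ there is an $s(r)$ such that every live word of length at least $s(r)$ contains a letter greater than $r$.

Define
$$b_0=e,\qquad b_j=\max\{\,b_{j-1}+e,\ s(r_{b_{j-1}+e})\,\}\quad(1\le j\le n),$$
and put $N=b_n$. By (a), it suffices to prove that $L_{N+1}=0$.

Suppose not. By (a), there is a live word of length $N$. Order the words of length $N$ by comparing letters at the *rightmost* position where they differ. This is a well-order. Let $w=i_1\cdots i_N$ be the least live word.

**Step 1: $i_d\le r_d$ for every $d$.** The suffix $i_{d+1}\cdots i_N$ does not annihilate $L_{d+1}$. By (a), $L_{d+1}$ is the sum of the spaces $L_1j_1\cdots j_d$ with $j_k\le r_k$ for all $k$. So some word $j_1\cdots j_di_{d+1}\cdots i_N$ with $j_d\le r_d$ is live. Minimality gives $i_d\le j_d\le r_d$.

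**Step 2: cutting $w$ into blocks.** Put $t_0=e$. For $1\le j\le n$, put $\rho_j=r_{b_{j-1}+e}$. By Step 1, the first $b_{j-1}+e$ letters of $w$ are at most $\rho_j$. The prefix of length $b_j$ is live, so it contains a letter greater than $\rho_j$. Let $t_j$ be the first position of such a letter. Then
$$b_{j-1}+e<t_j\le b_j.$$
Cutting $w$ after positions $t_0,\dots,t_n$ gives
$$w=u_0u_1\cdots u_nv.$$
Every $u_j$ has length at least $e$. For $j\ge1$, the last letter of $u_j$ is strictly greater than all preceding letters of $w$.

**Step 3: rewriting $w$.** For a word $u=k_1\cdots k_l$, put
$$\lambda(u)=[k_1,[k_2,\dots,[k_{l-1},k_l]\dots]]$$
in the free associative algebra, with $\lambda(k)=k$ for a single letter. All monomials of $\lambda(u)$ are rearrangements of $u$. Suppose that $k_l$ is strictly greater than the other letters. Induction using $\lambda(ku')=k\lambda(u')-\lambda(u')k$ then gives
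$$\lambda(u)=u+\text{a linear combination of words with last letter less than }k_l.\tag{2}$$

By the Jacobi identity, $\lambda(u_j)$ acts as $y\mapsto[y,z_j]$ for some $z_j\in L_{|u_j|}$. Also $L_1u_0\subseteq L_{e+1}$. So by (c), the element
$$F=\sum_{\sigma\in S_n}u_0\,\lambda(u_{\sigma(1)})\cdots\lambda(u_{\sigma(n)})\,v$$
annihilates $L_1$.

By (2), the summand for $\sigma=1$ is $w$ plus a combination of smaller words. Now let $\sigma\ne1$, and let $j$ be the largest index moved by $\sigma$, so that $\sigma(j)<j$. Consider a monomial in the expansion of this summand. If for some $k>j$ it uses a term of $\lambda(u_k)$ other than $u_k$, then the largest such $k$ shows that it is smaller than $w$. Otherwise it agrees with $w$ after position $t_j$, and its letter in position $t_j$ comes from $u_{\sigma(j)}$. That letter is less than $i_{t_j}$, so the monomial is again smaller than $w$.

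Thus $F-w$ is a combination of words smaller than $w$, all of which annihilate $L_1$. Hence $L_1w=0$, a contradiction. ∎

## 4. Proof of Theorem 1

For a pro-$p$ group $G$, let $\gamma_d$ be the terms of its closed lower central series. Put
$$L_d=\gamma_d/\gamma_{d+1}\gamma_d^p,\qquad L(G)=\bigoplus_{d\ge1}L_d.$$
Each $L_d$ is a profinite $\mathbb F_p$-vector space, and commutation makes $L(G)$ a graded Lie algebra.

The next lemma is the classical linearisation of a power law, applied to a coset as in Wilson and Zelmanov [WZ]. We give a proof because we need it for the lower central series.

**Lemma 4.1.** *If $G$ is a torsion pro-$p$ group, then $L(G)$ satisfies condition (c) of Proposition 3.1.*

*Proof.* By Baire's theorem there are a power $q>1$ of $p$, an open normal subgroup $N$, and $t\in G$ such that $(tx)^q=1$ for all $x\in N$. Choose $e$ with $\gamma_e\le N$.

Let $F$ be the abstract free group on $T,X_1,\dots,X_q$. Let $\epsilon_i$ be the endomorphism that kills $X_i$ and fixes the other generators. Define
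$$w_0=(TX_1\cdots X_q)^q,\qquad w_i=w_{i-1}\,\epsilon_i(w_{i-1})^{-1},\qquad w=w_q.$$
All these words vanish when $T=t$ and $X_1,\dots,X_q$ take values in $N$. Since the $\epsilon_i$ are commuting idempotents, $w$ lies in $K=\bigcap_i\ker\epsilon_i$.

The Lie ring $\bigoplus_k\gamma_k(F)/\gamma_{k+1}(F)$ is free. The image in degree $k$ of an element of $K\cap\gamma_k(F)$ is killed by every $\epsilon_i$, so it is an integer combination of Lie monomials involving every $X_i$. The corresponding group commutators lie in $K$. By induction on $k$, modulo any term of the lower central series, $w$ is therefore a product of powers of commutators in the generators, each involving every $X_i$.

In particular $w\in\gamma_q(F)$, and its image in degree $q$ is multilinear in $X_1,\dots,X_q$. Write this image as
$$f=\sum_{\sigma\in\operatorname{Sym}\{2,\dots,q\}}\alpha_\sigma[X_1,X_{\sigma(2)},\dots,X_{\sigma(q)}].$$
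Substitute $T=t$ and $X_i=x_i\in\gamma_{d_i}$, where all $d_i\ge e$, and put $D=\sum d_i$. Every commutator of length greater than $q$ that involves all the $X_i$ takes its value in $\gamma_{D+1}$. Since $w$ vanishes, we get $f(\bar x_1,\dots,\bar x_q)=0$ in $L_D$.

To compute the coefficients, use the Magnus homomorphism $T\mapsto1+\tau$, $X_i\mapsto1+\xi_i$ into noncommutative power series over $\mathbb F_p$. It sends $w_0$ to
$$1+(\tau+\xi_1+\dots+\xi_q)^q+\text{terms of higher degree}.$$
Passing from $w_{i-1}$ to $w_i$ deletes from the degree-$q$ term exactly the monomials not involving $\xi_i$. Hence
$$f(\xi_1,\dots,\xi_q)=\sum_{\rho\in S_q}\xi_{\rho(1)}\cdots\xi_{\rho(q)}.$$
Comparing coefficients of the monomials that begin with $\xi_1$ gives $\alpha_\sigma\equiv1\pmod p$ for all $\sigma$. So (c) holds with $n=q-1$. ∎

**Proposition 4.2.** *A torsion pro-$p$ group $G$ on which $A$ has few orbits is nilpotent.*

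*Proof.* We verify conditions (a) and (b) of Proposition 3.1 for $L(G)$.

We prove (a) by induction on $d$. The bracket $L_d\times L_1\to L_{d+1}$ is continuous and equivariant, and its values span a dense subspace. By Lemmas 2.1 and 2.3,
$$L_{d+1}=\sum_i[m_i,L_1]+\sum_i[L_d,h_i]$$
for finitely many $m_i\in L_d$ and $h_i\in L_1$. By induction, $L_d$ is spanned algebraically by brackets of $d$ elements of $L_1$. So there is a finite set $H_d\subseteq L_1$ that contains the $h_i$ and generates a subalgebra containing the $m_i$. Each $\operatorname{ad}m_i$ is a homogeneous polynomial of degree $d$ in the operators $\operatorname{ad}h$, $h\in H_d$. Hence $[m_i,L_1]\subseteq\sum_{h\in H_d}[L_d,h]$, which proves (a).

For (b), let $H\subseteq L_1$ be finite and put
$$Z_s=\{y\in L_1:[y,h_1,\dots,h_s]=0\text{ for all }h_1,\dots,h_s\in H\}.$$
These closed subspaces form an increasing chain. By Zelmanov's theorem, lifts to $G$ of any given $y$ and of the elements of $H$ generate a finite $p$-group. So the $Z_s$ cover $L_1$. By Baire's theorem one of them has finite index, and then a later one equals $L_1$. This proves (b).

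By Lemma 4.1 and Proposition 3.1, $L_d=0$ for some $d$. Thus the pro-$p$ group $\gamma_d/\gamma_{d+1}$ has trivial Frattini quotient, so it is trivial. It follows that $\gamma_d=\bigcap_k\gamma_k=1$. ∎

**Proof of Theorem 1.** Hypothesis 2 implies hypothesis 1. Indeed, it gives few orbits on $G$ by projection. Moreover, for fixed $g$, the pairs $(g,h)$ with $h\in\overline{\langle g\rangle}$ lie in distinct orbits. An infinite profinite group has at least $2^{\aleph_0}$ elements, so $g$ has finite order.

Assume hypothesis 1. If $G$ is pronilpotent, it is the Cartesian product of its Sylow subgroups. Only finitely many are nontrivial, by Lemma 2.2, and each is nilpotent, by Proposition 4.2. So $G$ is nilpotent.

It remains to find, in general, an invariant open pronilpotent subgroup. Consider the series in Wilson's structure theorem. If a factor is a Cartesian product of nonabelian finite simple groups, then these are its minimal closed normal subgroups, so $A$ permutes them. Such a factor is finite by Lemma 2.2. Thus $G$ has a finite series of invariant closed normal subgroups in which each factor is finite or pro-$p$ for some $p$.

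We use induction on the length of such a series. Let $K$ be its last nontrivial term. After applying the induction hypothesis to $G/K$ and passing to an invariant open subgroup containing $K$, we may assume that $G/K$ is pronilpotent. If $K$ is finite, take an invariant open subgroup meeting $K$ trivially.

Suppose that $K$ is pro-$p$. Write $G/K=\bar P\times\bar Q$, with $\bar P$ pro-$p$ and $\bar Q$ pro-$p'$. The group $\bar Q$ acts on $V=K/\Phi(K)$. By Maschke's theorem, the discrete dual of $V$ is a direct sum of finite simple modules. So $V$ is the Cartesian product of its nonzero isotypic components.

Since $A$ acts compatibly on $\bar Q$ and $V$, it permutes these components. By Lemma 2.2 there are only finitely many. On each component, $\bar Q$ acts with the same kernel as on one finite simple module. Hence the kernel $\bar Q_0$ of its action on $V$ is open. It is also $A$-invariant.

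Let $G_0$ and $P$ be the preimages in $G$ of $\bar P\times\bar Q_0$ and $\bar P$. By the Schur–Zassenhaus theorem, $G_0=P\rtimes Q$ with $Q\cong\bar Q_0$. The pro-$p'$ group $Q$ centralises $K/\Phi(K)$, so it centralises $K$. It also centralises $P/K$, so by coprime action it centralises $P$. Therefore $G_0=P\times Q$ is invariant, open and pronilpotent. ∎

## 5. An extension in which lifts are conjugate

We now turn to Theorem 2. Fix $p$ and $c$.

A **filtered group** will mean a finite $p$-group $P$ with subgroups $P=P_1\ge P_2\ge\cdots$ such that
$$P_{c+1}=1,\qquad[P_i,P_j]\le P_{i+j},\qquad g^p\in P_{pi}\ \text{ for }g\in P_i.$$
The **weight** $\nu(g)$ is the largest $i$ with $g\in P_i$, and $\nu(1)=\infty$. Subgroups carry the induced filtration. An **embedding** is a weight-preserving homomorphism; it is necessarily injective. We write $\operatorname{Aut}_\nu(P)$ for the group of weight-preserving automorphisms.

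A **basis** of $P$ is a list $x_1,\dots,x_r$ of nontrivial elements such that, for each $i$, those of weight $i$ give a basis of the $\mathbb F_p$-space $P_i/P_{i+1}$. Then $|P|=p^r$.

Put $\Lambda=\mathbb F_pP$. For $n\in\mathbb Z$, let $E_n$ be the span of the products $(g_1-1)\cdots(g_l-1)$ with $l\ge0$ and $\sum\nu(g_j)\ge n$. Thus $E_n=\Lambda$ for $n\le0$, and $E_iE_j\subseteq E_{i+j}$. Since the augmentation ideal is nilpotent, $E_n=0$ for large $n$.

We need the basis theorem of Jennings and Lazard [J, L] with an arbitrary ordering of the basis.

**Lemma 5.1.** *Let $x_1,\dots,x_r$ be a basis of $P$, in any order. The monomials*
$$(x_1-1)^{k_1}\cdots(x_r-1)^{k_r},\qquad0\le k_j<p,$$
*whose weight $\sum k_j\nu(x_j)$ is at least $n$ form a basis of $E_n$.*

*Proof.* The map $g\mapsto g-1$ induces homomorphisms $P_i/P_{i+1}\to E_i/E_{i+1}$. So the graded algebra $\bigoplus_{n\ge0}E_n/E_{n+1}$ is generated by the classes $\xi_j$ of $x_j-1$ in degree $\nu(x_j)$. The identities
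$$(g-1)(h-1)-(h-1)(g-1)=hg\,(g^{-1}h^{-1}gh-1),\qquad(g-1)^p=g^p-1$$
show that $\xi_i\xi_j-\xi_j\xi_i$ and $\xi_j^p$ are linear combinations of $\xi_1,\dots,\xi_r$. By induction on the length of a product, the $p^r$ ordered monomials with exponents less than $p$ span the graded algebra. Its dimension is $|P|=p^r$, so they form a homogeneous basis. The lemma follows. ∎

**Lemma 5.2.** *Let $H\le P$ and $I=\sum_{h\in H}\Lambda(h-1)$. Then*
$$I\cap E_n=\sum_{1\ne h\in H}E_{n-\nu(h)}(h-1).$$

*Proof.* The inclusion $\supseteq$ is clear. Extend a basis of $H$ to a basis of $P$, and put the basis elements of $H$ last. There are $|P|-|P:H|$ monomials that involve at least one of these elements, and all lie in $I$. Since $\Lambda/I\cong\mathbb F_p[P/H]$, they form a basis of $I$. By Lemma 5.1, those of weight at least $n$ span $I\cap E_n$. Splitting off the last factor of each gives the inclusion $\subseteq$. ∎

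Make $\Lambda^*=\operatorname{Hom}(\Lambda,\mathbb F_p)$ a left $\Lambda$-module by $(a\varphi)(b)=\varphi(ba)$. For $i\ge0$ put
$$D_i=\{\varphi\in\Lambda^*:\varphi(E_{c+1-i})=0\}.$$
These form a descending chain of submodules, with $E_jD_i\subseteq D_{i+j}$ and $D_{c+1}=0$. Define
$$P^+=D_1\rtimes P,\qquad P_i^+=D_i\rtimes P_i\quad(i\ge1),$$
with multiplication $(m,g)(m',g')=(m+gm',gg')$.

This is again a filtered group. Normality of the $P_i^+$ and the commutator condition follow from $(g-1)D_j\subseteq D_{i+j}$ for $g\in P_i$. The power condition follows from
$$(m,g)^p=((g-1)^{p-1}m,\ g^p).$$
Let $\pi:P^+\to P$ be the projection. It maps $P_i^+$ onto $P_i$.

**Proposition 5.3.**

*(i) Every $\alpha\in\operatorname{Aut}_\nu(P)$ lifts to an element of $\operatorname{Aut}_\nu(P^+)$.*

*(ii) Let $f,f':H\to P^+$ be embeddings of a filtered group. Suppose that $\pi f=\pi f'$ and that this map is an embedding. Then there is $\theta\in\operatorname{Aut}_\nu(P^+)$ with $\pi\theta=\pi$ and $\theta f=f'$.*

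*Proof.* (i) Extend $\alpha$ linearly to $\Lambda$. It preserves each $E_n$, and $(m,g)\mapsto(m\circ\alpha^{-1},\alpha(g))$ is the required lift.

(ii) Identify $H$ with its image in $P$. Write $f(h)=(\delta_1(h),h)$ and $f'(h)=(\delta_2(h),h)$, and put $\delta=\delta_2-\delta_1$. Then
$$\delta(hk)=\delta(h)+h\delta(k),\qquad\delta(h)\in D_{\nu(h)}\quad(h\ne1).$$
Choose representatives $t$ of the left cosets $tH$ in $P$, and define $\varphi\in\Lambda^*$ by $\varphi(th)=\delta(h)(t)$. For $h,k\in H$,
$$((k-1)\varphi)(th)=\delta(hk)(t)-\delta(h)(t)=(h\delta(k))(t)=\delta(k)(th).$$
Thus $\delta(k)=(k-1)\varphi$ for all $k\in H$.

If $1\ne h\in H$ and $a\in E_{c+1-\nu(h)}$, then $\varphi(a(h-1))=\delta(h)(a)=0$. By Lemma 5.2, $\varphi$ vanishes on $I\cap E_{c+1}$. So there is a linear functional $\psi$ on $\Lambda$ that agrees with $\varphi$ on $I$ and vanishes on $E_{c+1}$. Then $\psi\in D_0$, and $(h-1)\psi=\delta(h)$ for all $h\in H$.

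Define
$$\theta(m,g)=(m+(g-1)\psi,\ g).$$
For $g\in P_i$ we have $(g-1)\psi\in D_i$, so $\theta$ maps each $P_i^+$ bijectively to itself. It is a homomorphism because $(gg'-1)\psi=(g-1)\psi+g(g'-1)\psi$. By construction, $\pi\theta=\pi$ and $\theta f=f'$. ∎

The next lemma supplies nontrivial commutators.

**Lemma 5.4.** *Suppose that $\dim P/P_2\ge c$. Let $y_1,\dots,y_r\in P$ have pairwise distinct weights with sum $w<c$, where $r=0$ is allowed. Then there is $m\in D_1$ such that*
$$(y_1-1)\cdots(y_r-1)m\in D_{w+1}\setminus D_{w+2}.$$

*Proof.* Extend the $y_i$ to a basis of $P$. At most one of them has weight $1$, so we can choose further basis elements $z_1,\dots,z_{c-1-w}$ of weight $1$. Put
$$a=(y_1-1)\cdots(y_r-1),\qquad b=(z_1-1)\cdots(z_{c-1-w}-1).$$
For a suitable ordering of the basis, $ba$ is a monomial of weight $c-1$. Hence $ba\notin E_c$ by Lemma 5.1, and there is $m\in D_1$ with $m(ba)\ne0$. We have $am\in D_{w+1}$. Since $(am)(b)\ne0$ and $b\in E_{c-1-w}$, we have $am\notin D_{w+2}$. ∎

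## 6. Proof of Theorem 2

Let $P(0)$ be elementary abelian of order $p^c$, with $P(0)_2=1$. Define
$$P(k+1)=P(k)^+,\qquad G=\varprojlim_kP(k),\qquad G_i=\varprojlim_kP(k)_i.$$
Let $\pi_k:G\to P(k)$ be the projections, which are surjective. Let $A$ be the group of compatible sequences $(\alpha_k)$ with $\alpha_k\in\operatorname{Aut}_\nu(P(k))$. It is a closed subgroup of a product of finite groups. It acts continuously on $G$ and respects the given inverse system.

The series $(G_i)$ satisfies the commutator and power conditions of §5, and $G_{c+1}=1$. So $G$ is nilpotent of class at most $c$ and has finite exponent. In particular, it is locally finite.

Define weights in $G$ using $(G_i)$. For each $g\in G$, the sequence $\nu(\pi_kg)$ is nonincreasing and is eventually equal to $\nu(g)$.

### The action is small

Let $\mathbf g\in G^n$, and let $H$ be the finite subgroup generated by its entries. There is a $k$ such that $\pi_l|_H$ is an embedding for all $l\ge k$. Call such a $k$ a *stable level* for $\mathbf g$.

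**Claim.** *If $k$ is a stable level for both $\mathbf g$ and $\mathbf g'$, and $\pi_k\mathbf g=\pi_k\mathbf g'$, then $\mathbf g$ and $\mathbf g'$ lie in the same $A$-orbit.*

Let $H$ and $H'$ be the subgroups they generate. The map $\pi_k$ embeds both with the same image. So there is a weight-preserving isomorphism $\iota:H\to H'$ with $\iota\mathbf g=\mathbf g'$. For $l\ge k$, put $f_l=\pi_l|_H$ and $f_l'=\pi_l\iota$. These are embeddings of $H$ in $P(l)$, and $f_k=f_k'$.

We construct compatible $\alpha_l\in\operatorname{Aut}_\nu(P(l))$ with $\alpha_lf_l=f_l'$ for $l\ge k$. Take $\alpha_l$ to be the identity for $l\le k$. Given $\alpha_l$ with $l\ge k$, lift it to $\beta\in\operatorname{Aut}_\nu(P(l+1))$ by Proposition 5.3(i). The embeddings $\beta f_{l+1}$ and $f_{l+1}'$ both project to the embedding $f_l'$. By Proposition 5.3(ii), there is a $\theta\in\operatorname{Aut}_\nu(P(l+1))$ inducing the identity on $P(l)$ such that $\theta\beta f_{l+1}=f_{l+1}'$. Put $\alpha_{l+1}=\theta\beta$.

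The resulting element of $A$ sends $\mathbf g$ to $\mathbf g'$, proving the claim.

There are only countably many pairs $(k,\mathbf x)$ with $\mathbf x\in P(k)^n$. Hence $A$ has countably many orbits on $G^n$.

### Open subgroups

Every subgroup of $G$ has class at most $c$, and therefore derived length at most $\lfloor\log_2c\rfloor+1$. Every open subgroup contains $\ker\pi_k$ for some $k$. So it suffices to show that $\ker\pi_k$ attains both bounds.

For $l\ge k$, let $K(l)$ be the kernel of $P(l)\to P(k)$. It is a quotient of $\ker\pi_k$. Identify $P(l)$ with a subgroup of $P(l+1)$ by the embedding $g\mapsto(0,g)$. Then
$$K(l+1)=D_1\rtimes K(l),$$
where $D_1$ is the module constructed from $P(l)$. For $y\in K(l)$ and $m\in D_1$, the element $(y-1)m$ is the group commutator $ymy^{-1}m^{-1}$. Also $\dim P(l)/P(l)_2\ge c$, because this space maps onto $P(0)$. So Lemma 5.4 applies to every $P(l)$.

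We claim that, for $1\le j\le c$, the group $\gamma_j(K(k+j))$ contains an element of weight exactly $j$. For $j=1$, use Lemma 5.4 with $r=0$. If $y$ is such an element for some $j<c$, the lemma gives an element $(y-1)m\in\gamma_{j+1}(K(k+j+1))$ of weight $j+1$. Thus $\ker\pi_k$ has class $c$.

Similarly, whenever $2^j\le c$, the derived subgroup $K(k+j+1)^{(j)}$ contains an element $x_j$ of weight $2^j$. The case $j=0$ was just proved. Given $x_0,\dots,x_{j-1}$, apply Lemma 5.4 in $P(k+j)$ with $w=2^j-1$. It gives an element
$$x_j=(x_{j-1}-1)\cdots(x_1-1)(x_0-1)m$$
of weight $2^j$. Since $x_i$ lies in the $i$th derived subgroup, applying $x_i-1$ to an element of $D_1$ in the $i$th derived subgroup gives an element of the next one. So $x_j\in K(k+j+1)^{(j)}$.

Hence $\ker\pi_k$ has derived length $\lfloor\log_2c\rfloor+1$. This proves Theorem 2. ∎

## 7. Proof of Theorem 3

Let $R$ be a small profinite ring and $J$ its Jacobson radical, which is a closed invariant ideal. The image of $J$ in each finite continuous quotient of $R$ lies in the radical of that quotient. So $J$ is an inverse limit of finite nilpotent rings.

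The same is then true of the ring $S$ of matrices $\begin{pmatrix}a&m\\0&0\end{pmatrix}$ with $a,m\in J$. Adjoining an identity formally, we obtain a pronilpotent group
$$\Gamma=1+S=\left\{\begin{pmatrix}1+a&m\\0&1\end{pmatrix}:a,m\in J\right\}.$$
As an $A$-space, $\Gamma$ is $J\times J$, so it is small. By Theorem 1 it is nilpotent, say of class at most $d$.

For $x=\begin{pmatrix}1+a&0\\0&1\end{pmatrix}$ and $y=\begin{pmatrix}1&m\\0&1\end{pmatrix}$ we have
$$xyx^{-1}y^{-1}=\begin{pmatrix}1&am\\0&1\end{pmatrix}.$$
Iterating gives $a_1\cdots a_dm=0$ for all $a_1,\dots,a_d,m\in J$. Thus $J^{d+1}=0$. Since $J$ is open by [KW1], every small profinite ring has an open nilpotent ideal.

For the second assertion, take the group $G$ of §6 with $c=2$. Then $V=G/G_2$ and $W=G_2$ are profinite $\mathbb F_p$-vector spaces, and $W$ is central in $G$. Commutation induces a continuous $A$-equivariant bilinear map $b:V\times V\to W$. On $R=V\oplus V\oplus W$ define
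$$(u,v,w)(u',v',w')=\bigl(0,\ 0,\ b(u,v')+b(u',v)\bigr).$$
This product is commutative, and all triple products vanish. The ring $R$ is the inverse limit of the finite rings defined in the same way from the groups $P(k)$, and $A$ acts on this system. As an $A$-space, $R$ is an image of $G\times G\times G_2$, so it is small.

Every open subring of $R$ contains $V_0\oplus V_0\oplus0$ for some open subspace $V_0\le V$. The preimage of $V_0$ in $G$ is nonabelian by Theorem 2, so $b(V_0,V_0)\ne0$. Hence the subring has nonzero multiplication. ∎
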